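# The McKay–Navarro conjecture for groups with abelian Sylow subgroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Navarro's Galois refinement of the McKay conjecture, at every prime, for all finite groups with abelian Sylow $p$-subgroups. The result holds block by block and for Galois and group automorphisms acting together. It also gives the Galois Alperin weight conjecture for the blocks concerned, which include every principal block with abelian defect groups. The proof constructs an equivariant map from local to global class functions by counting covers of the $p$-adic projective line.

## 1. Introduction

Rossi [Ro1] proved Späth's Character Triple Conjecture [Sp], an equivariant form of Dade's conjecture, for $p$-solvable groups, leaving Galois automorphisms aside. The larger question is whether the local–global character counts respect their natural symmetries beyond the $p$-solvable case. The McKay conjecture is now a theorem of Cabanes and Späth [CS], and a recent preprint [OAI] proves the numerical Alperin weight conjecture. Neither result controls the Galois action.

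Let $G$ be a finite group, $P$ a Sylow $p$-subgroup and $N=N_G(P)$. Fix a multiple $n$ of $|G|$ and a primitive $n$-th root of unity $\zeta\in\overline{\mathbb Q}_p$. Put
$$\mathcal O=\mathbb Z_p[\zeta],\qquad \mathcal H=\operatorname{Gal}(\mathbb Q_p(\zeta)/\mathbb Q_p).$$
The *McKay–Navarro conjecture* [Na2, Conjecture A] states that each $\sigma\in\mathcal H$ fixes equally many irreducible characters of $p'$-degree of $G$ and of $N$. Its blockwise form is the *Alperin–McKay–Navarro conjecture* [Na2, Conjecture B].

### Previous results

The McKay–Navarro conjecture is known for:

- cyclic Sylow subgroups [Na2];
- $p$-solvable groups [Tu];
- alternating groups [BN];
- groups of Lie type in defining characteristic [Ru];
- the prime $2$ [RS1];
- automorphisms $\sigma$ of $p$-power order that fix the $p'$-roots of unity [RS2].

Both forms have been reduced to conditions on simple groups [NSV, Ch]. For odd non-defining primes these conditions are open in general; see [RSST] for partial results and [Ch] for further known families of blocks. The Galois Alperin weight conjecture is known for groups with abelian Sylow $2$-subgroups [FFZ]. For abelian defect groups, these conjectures would follow from an open strengthening of Broué's conjecture [KL, HY].

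### New results

From now on **$P$ is abelian**, $B$ is a block of $G$ with defect group $P$, and $b$ is its Brauer correspondent in $N$. Let $\operatorname{Aut}(G)_P$ be the stabilizer of $P$. A pair $(\alpha,\sigma)\in\operatorname{Aut}(G)_P\times\mathcal H$ acts on characters by $\chi\mapsto\sigma\circ\chi\circ\alpha$.

**Theorem A.** *Every $(\alpha,\sigma)\in\operatorname{Aut}(G)_P\times\mathcal H$ has equally many fixed points*

1. *in $\operatorname{Irr}(B)$ and in $\operatorname{Irr}(b)$, also when only the characters over a given character of $\mathbf Z(G)$ are counted;*
2. *in $\operatorname{IBr}(B)$ and in $\operatorname{IBr}(b)$.*

*In particular, the McKay–Navarro conjecture holds for every finite group with abelian Sylow $p$-subgroups, and the Alperin–McKay–Navarro conjecture holds for its blocks of maximal defect.*

This covers, for example, all finite reductive groups at the non-defining primes that do not divide the order of the Weyl group, and all their extensions by $p'$-groups.

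Theorem A comes from an integral statement. Let $\operatorname{CF}(G)$ be the module of $\mathcal O$-valued class functions, and let $\operatorname{CF}(B)$ be its intersection with the $\mathbb Q_p(\zeta)$-span of $\operatorname{Irr}(B)$. Let $\Gamma$ be the group of permutations of $G$ of the form
$$\gamma(g)=c\,\alpha(g)^u,\qquad c\in\mathbf Z(G),\quad \alpha\in\operatorname{Aut}(G)_P,\quad (\zeta\mapsto\zeta^u)\in\mathcal H .$$
It acts $\mathcal O$-linearly on $\operatorname{CF}(G)$ and $\operatorname{CF}(N)$ by $f\mapsto f\circ\gamma$. Let $\Gamma_B$ be the stabilizer of $\operatorname{CF}(B)$, which is also that of $\operatorname{CF}(b)$.

**Theorem B.** *$\operatorname{CF}(B)\cong\operatorname{CF}(b)$ as $\mathcal O\Gamma_B$-modules.*

As in [Ro1], let $\mathcal C^d(B)_+$ and $\mathcal C^d(B)_-$ be the sets of pairs $(\mathbb D,\vartheta)$ of the following kind. The $p$-chain $\mathbb D$ starts at $O_p(G)$ and has even, respectively odd, length. The character $\vartheta\in\operatorname{Irr}(G_{\mathbb D})$ has defect $d$, and its block induces $B$.

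**Corollary C.**

1. *The blockwise Galois Alperin weight conjecture holds for $B$: there is an $\mathcal H_B$-equivariant bijection between $\operatorname{IBr}(B)$ and the conjugacy classes of $B$-weights.*
2. *If $P\neq O_p(G)$, then for every $d$ the sets $\mathcal C^d(B)_+/G$ and $\mathcal C^d(B)_-/G$ afford the same permutation character of $(\operatorname{Aut}(G)_P\times\mathcal H)_B$.*

**Scope.** We do not prove the Character Triple Conjecture. We obtain equal numbers of fixed points, which is Navarro's original formulation. We do not obtain equivariant bijections for non-cyclic groups of symmetries, or isomorphisms of character triples. Non-abelian Sylow subgroups and blocks of smaller defect are not treated.

### Method

We show that $\operatorname{CF}(b)$ is a direct summand of $\operatorname{CF}(B)$ without using the classification of finite simple groups. The classification enters only through two published theorems, which give equality of ranks.

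For a suitable local subgroup $H$ we count covers of the line whose structure group reduces to $H$ over a closed $p$-adic disc. This gives maps between $\operatorname{CF}(H)$ and $\operatorname{CF}(G)$. They commute with $\mathcal H$ because $\mathcal H$ preserves the $p$-adic absolute value. Their composite is an explicit operator plus an error term. Products of error terms count covers of a chain of annuli, and we show that long products vanish modulo $p$.

The idea that a cover with generic branch points and a small Galois orbit must have $p$-local monodromy comes from [OAI], where it is applied to traces in genus one. We use no result of that paper. The invariants $\omega_\lambda$ of Section 3 are a form of the deformation data of [We]. Splitting a differential module by reduced eigenvalues is a standard device in $p$-adic differential equations [Ke].

## 2. Set-up

We use block theory as in [Na1]. Until Section 7, assume that $R=O_p(G)\neq P$, and write bars for images modulo $R$. Let $p^k$ be the exponent of $\bar P$ and put
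$$Z=\{x^{p^{k-1}}:x\in\bar P\}\neq1 .$$
Let $H$ and $C$ be the preimages in $G$ of $N_{\bar G}(Z)$ and $C_{\bar G}(Z)$. Then $P\le C\trianglelefteq H$ and $H=CN$. The quotient $H/C$ is a $p'$-group, and $O_p(H)>R$. Both $H$ and $C$ are $\Gamma$-stable. Put $\beta=b^H$, so that $\beta^G=B$.

**Proposition 2.1.** *$\operatorname{CF}(\beta)$ is isomorphic to a direct summand of the $\mathcal O\Gamma_B$-module $\operatorname{CF}(B)$.*

Sections 3–6 prove this proposition.

### Covers

A *$G$-cover* is a finite étale $G$-torsor, not necessarily connected. An *$H$-reduction* of it is an open and closed $H$-stable subspace that is an $H$-torsor. The $H$-reductions of $Y$ correspond to the $\bar H$-reductions of $Y/R$, and we identify them. Over a region containing branch points we pass to the normalization.

Analytic spaces are Berkovich spaces. A point is *classical* if its residue field is finite over the ground field. We use four standard facts.

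**(F1) Riemann existence.** Let $X$ be a finite set of *marks* in $\mathbb G_m$, over an algebraically closed field $\Omega\supset\mathbb Q_p(\zeta)$. A *pointed* cover of $\mathbb G_m\setminus X$ is a cover $Y$ with a point over $\Omega((z^{1/n}))$. The substitution $z^{1/n}\mapsto\zeta z^{1/n}$ moves this point by an element $m_0(Y)\in G$. Applied to a point over $\Omega((z^{-1/n}))$, it gives an element $m_\infty(Y)$, whose conjugacy class does not depend on that point.

Pointed covers correspond bijectively, and functorially in $G$, to tuples $(g_0,(g_x)_{x\in X})$ of elements of $G$. Here $m_0=g_0$, the local monodromy at $x$ is conjugate to $g_x$, and $m_\infty$ is conjugate to $g_0\prod_xg_x$ for a fixed ordering of $X$.

**(F2) Families.** Let the marks be disjoint sections over a smooth variety whose ground field contains $\mathbb Q_p(\zeta)$. Pointed covers with given $m_0$ are parametrized by a finite étale scheme $\mathcal M$ over that variety, which carries a universal cover. The normalization of this cover over $\mathbb P^1\times\mathcal M$ is finite and flat, and its fibres over $\mathcal M$ are smooth. See [SGA1, XII–XIII] and [De, §15] for (F1) and (F2).

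**(F3) Spreading.** A reduction to a subgroup over a compact set extends to a neighbourhood of that set. Indeed, it is a continuous equivariant map to a finite coset space, and our finite morphisms are proper maps of locally compact Hausdorff spaces.

**(F4) Tame covers.** Over a complete algebraically closed field, a connected Galois étale cover of the circle $|z|=1$ of degree $e$ prime to $p$ is given by $\tau^e=z$ [Be, §6.3].

## 3. A projector from Kummer theory

Let $F$ be a complete discretely valued extension of $\mathbb Q_p(\zeta)$, with valuation ring $O_F$ and residue field $\tilde F$. A derivation $\partial$ of $F$ is *contracting* if $|\partial f|\le|f|$ for all $f$.

A contracting derivation remains contracting on a tamely ramified extension. For unramified extensions this follows from étaleness. For $F(\varpi^{1/e})$, with $\varpi$ a uniformizer and $p\nmid e$, it follows from $\partial\varpi^{1/e}/\varpi^{1/e}=\partial\varpi/(e\varpi)$.

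Fix a contracting $\partial$ and put $\theta=p^k\partial$. Let $A$ be the algebra of a $\bar G$-cover of $\operatorname{Spec}F$. For a field factor $L$ of $A$, the wild inertia group $Q_L\le\bar G$ is abelian of exponent dividing $p^k$. Its fixed field $L_0$ is tame over $F$. Kummer theory gives
$$L=\bigoplus_{\lambda\in\operatorname{Irr}(Q_L)}L_0y_\lambda ,$$
where $Q_L$ acts on $y_\lambda\neq0$ by $\lambda$. Since $y_\lambda^{p^k}\in L_0$, we have
$$\ell_\lambda:=\frac{\theta y_\lambda}{y_\lambda}=\frac{\partial(y_\lambda^{p^k})}{y_\lambda^{p^k}}\in O_{L_0},\qquad \theta(ay_\lambda)=(\ell_\lambda a+p^k\partial a)y_\lambda\quad(a\in L_0).\tag{3.1}$$

Let $\omega_\lambda=\omega_\lambda(\partial)\in\tilde L_0$ be the residue of $\ell_\lambda$. It is independent of $y_\lambda$, is $O_F$-linear in $\partial$, and satisfies $\omega_{\lambda\mu}=\omega_\lambda+\omega_\mu$. If $\lambda^{p^{k-1}}=1$, then $\ell_\lambda$ is $p$ times a logarithmic derivative in $L_0$, so $\omega_\lambda=0$.

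Let $Z_L$ be the intersection of the kernels of those $\lambda$ with $\omega_\lambda=0$. Then
$$Z_L\le Q_L^{\,p^{k-1}},\qquad \omega_\lambda=\omega_\mu\iff\lambda|_{Z_L}=\mu|_{Z_L}.\tag{3.2}$$
The $|Z_L|$ distinct values of $\omega_\lambda$ are permuted by $\operatorname{Gal}(\tilde L_0/\tilde F)$. They are therefore the roots of a separable monic polynomial $\mathsf F(t)\in\tilde F[t]$, which does not depend on $L$.

Let $\Pi$ be the $F$-linear projector of $A$ that averages over $Z_L$ on each factor $L$. It has rank $|\bar G|/|Z_L|$. We write polynomials in $\theta$ with coefficients on the left.

**Lemma 3.1.** *The powers of $\theta$ on $A$ are uniformly bounded, and $\Pi A=\{a:\theta^ma\to0\}$. Moreover, let $\phi\in O_F[t]$ have reduction $\tilde\phi$.*

1. *If $\phi(\theta)^mv\to0$ for all $v$ in an $F$-spanning subset of $A$, then $\tilde\phi(\omega_\lambda)=0$ for all $\lambda$.*
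2. *If $\tilde\phi(0)=1$ and $\tilde\phi$ vanishes at every nonzero $\omega_\lambda$, then $\phi(\theta)^{p^m}\to\Pi$.*

*Proof.* Use the norm $\|\sum a_\lambda y_\lambda\|=\max|a_\lambda|$. By (3.1), $\phi(\theta)$ preserves $L_0y_\lambda$, has norm at most $1$, and reduces there to multiplication by $\tilde\phi(\omega_\lambda)$. If this value is zero, the operator has norm less than $1$. If it is nonzero, the operator is an isometry. If it is $1$, the $p^m$-th powers tend to the identity. All the assertions follow. ∎

The projector has a unique expression $\Pi=\sum_{g\in\bar G}a_g\,g$ with $a_g\in A$. The $L$-component of $a_g$ is $1/|Z_L|$ if $g\in Z_L$, and is $0$ otherwise.

By (3.2), $Z_L$ lies in a conjugate of $Z$. Call $A$ *full* if $|Z_L|=|Z|$.

**Lemma 3.2.** *A full algebra has exactly one $H$-reduction. Its idempotent is*
$$\varepsilon=\prod_{g\in Z}\bigl(|Z|\,a_g\bigr).$$

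*Proof.* The element $\varepsilon$ is the idempotent of the factors with $Z_L=Z$. The map $L\mapsto Z_L$ is equivariant and takes values in the conjugates of $Z$, so these factors form an $H$-reduction. Conversely, if $L$ lies in any $H$-reduction, then $Q_L\le\bar H$. Hence $Z_L\le Q_L^{\,p^{k-1}}\le Z$, and so $Z_L=Z$. ∎

**Lemma 3.3.** *Let $\mathcal R\supset\mathcal O$ be a normal Noetherian domain. Let $A^\circ$ be its integral closure in the algebra of a $\bar G$-cover of its fraction field. Let $\partial$ be a derivation of $\mathcal R$ that preserves every height one prime which contains $p$ or ramifies in $A^\circ$. Then*
$$V=\sum_{m\ge0}\mathcal R\,\theta^mA^\circ\subset p^{-c}A^\circ$$
*for some $c$. Thus $V$ is finitely generated and $\theta$-stable, and $\theta$ is $\mathcal R$-linear on $V/pV$.*

*Proof.* The module $A^\circ$ is finite and is the intersection of its localizations at the height one primes of $\mathcal R$. At a prime not containing $p$, either the extension is étale, or it is tamely ramified and $\partial$ preserves the prime. In both cases $\partial$ preserves the localization of $A^\circ$. At each of the finitely many height one primes containing $p$, the powers of $\theta$ are bounded by Lemma 3.1, applied to the completion. ∎

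## 4. Three operators

Take elements $y_x$ $(x\in P)$ of absolute value $1$ whose residues are algebraically independent over $\mathbb F_p$. The circle $|z|=1$ with these marks is called a *wall*.

Let $Y$ be a cover of a punctured line, defined over a complete discretely valued field $E$, whose marks on this circle are the $y_x$. We call $Y$ *full on the wall* if $Y/R$ is full over the Gauss completion of $E(z)$, for $\partial=d/dz$. By the description of $\Pi A$ in Lemma 3.1, finite extensions of $E$ do not affect this property.

By Lemma 3.2, a full cover has at most one $H$-reduction over any disc or annulus containing the wall. If that reduction exists geometrically, it is therefore defined over $E$.

### Weights

Let $Y'$ be an $H$-cover of the wall minus its marks. If some local monodromy is not a $p$-element, put $w(Y')=0$. Otherwise $Y'/C$ extends to an étale cover of the circle. We then let $w(Y')$ be the number of its geometric components $T$ with the following property:

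> For each $x\in P$ there is a point of $T$ above $y_x$ at which the $C$-cover $Y'\to Y'/C$ has local monodromy conjugate to $x$ in $C$.

**Lemma 4.1.** *If $Y$ has an $H$-reduction $Y'$ over the wall with $w(Y')\neq0$, then $Y$ is full on the wall.*

*Proof.* Enlarge $E$ as necessary. Choose a component $T$ with the stated property, and a factor $L$ above it. By (F4), $T$ is a circle $\tau^e=z$ with $p\nmid e$. We have $Q_L\le\bar C$ and $Z_L\le Z$.

Let $\mu$ be a nontrivial character of $Z$. The group $\bar C$ has abelian Sylow $p$-subgroups and centralizes $Z$, so transfer gives $Z\cap[\bar C,\bar C]=1$. Hence $\mu$ extends to a linear character $\lambda$ of $\bar C$ of order dividing $p^k$. Choose $x\in P$ with $\mu(\bar x^{p^{k-1}})\ne1$. Then $\lambda(\bar x)$ has order $p^k$.

Take a nonzero $\lambda$-eigenfunction $v$ on the normalization of $Y'/R$ above $T$, and put $f=v^{p^k}$. This is an analytic function on $T$. Its order is divisible by $p$ at every point not above a mark. Its order is prime to $p$ at the specified point above $y_x$.

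The points of $T$ above the marks have distinct reductions. So, after scaling $f$ to norm $1$, its reduction has order prime to $p$ at some point. Thus $\partial f/f$ has nonzero reduction, that is, $\omega_{\lambda|Q_L}\neq0$. By (3.2), $\mu$ is nontrivial on $Z_L$. As $\mu$ was arbitrary, $Z_L=Z$. ∎

We may therefore put $w(Y)=w(Y')$ when such a reduction $Y'$ exists, and $w(Y)=0$ otherwise.

### The operators

Now consider covers of $\mathbb G_m\setminus\{y_x\}$ over a complete algebraically closed field. Define
$$\Psi:\operatorname{CF}(G)\to\operatorname{CF}(H),\qquad \Phi:\operatorname{CF}(H)\to\operatorname{CF}(G),\qquad \Theta:\operatorname{CF}(H)\to\operatorname{CF}(H)$$
as follows.

- $(\Psi f)(h)=\sum w(Y)f(m_\infty(Y))$. The sum is over the pointed $G$-covers with $m_0=h$ that have an $H$-reduction over $|z|\le1$ containing the base point.
- $(\Phi f)(g)=\sum w(Y)f(m_\infty(Y'))$. The sum is over the pointed $G$-covers with $m_0=g$ and $w(Y)\ne0$ that have an $H$-reduction $Y'$ over $|z|\ge1$.
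- $(\Theta f)(h)=\sum w(Y')f(m_\infty(Y'))$. The sum is over the pointed $H$-covers $Y'$ with $m_0=h$.

Moving the base point shows that these are class functions. Geometric connected components are unchanged by extension of the ground field. Hence the operators do not depend on that field, or on the choice of the $y_x$.

**Lemma 4.2.** *The operators $\Psi,\Phi,\Theta$ commute with $\Gamma$.*

*Proof.* First let $\gamma(g)=\alpha(g)^u$. The Gauss completion of $\mathbb Q_p(\zeta)(y_x:x\in P)$ has an isometric automorphism with $\zeta^u\mapsto\zeta$ and $y_x\mapsto y_{\gamma(x)}$. This is where membership in $\mathcal H$ is needed. The automorphism extends isometrically to the completed algebraic closure.

Transport covers by this automorphism, and transport their group actions by $\alpha$. This bijection applies $\gamma$ to all monodromy elements and to the labels of the marks. It preserves the two discs, the $H$-reductions and the weights. So the operators commute with $\gamma$.

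For $\gamma(g)=cg$ with $c$ central, twist each cover by the Kummer cover of $\mathbb G_m$ with monodromy $c$. This multiplies $m_0$ and $m_\infty$ by $c$. Since $c\in C$, it changes neither $Y/C$ nor the local monodromies at the marks. ∎

Extend class functions linearly to the group algebra. A central element $a$ acts on them by $(af)(g)=f(ga)$. The block idempotent $e_B=\sum_g e_B(g)g$ then acts as the projection onto $\operatorname{CF}(B)$.

**Lemma 4.3.** *The operator $\Theta$ commutes with $e_\beta$ and is invertible on $\operatorname{CF}(\beta)$.*

*Proof.* For $h\in H$ put $H_h=C\langle h\rangle$. Let $\kappa_h\in\mathbf Z(\mathcal OC)$ be the product, over all $x\in P$, of the sum of the $H_h$-class of $x$. We claim that
$$(\Theta f)(h)=|H:H_h|\,f(h\kappa_h).\tag{4.1}$$

Only tuples $(h,(g_x))$ with all $g_x\in C$ contribute. For these, $Y'/C$ has $|H:H_h|$ components, and each stays connected over the circle. The component of the base point has the property defining $w$ exactly when $g_x$ is $H_h$-conjugate to $x$ for every $x$. It therefore contributes $f(h\kappa_h)$ in total.

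Since $H=CN$, the condition for any other component is obtained by replacing each $x$ by its conjugate under one fixed element of $N$. This permutes the commuting factors of $\kappa_h$, and (4.1) follows.

Block idempotents of $H$ are supported on $C_H(O_p(H))\le C$. So $e_\beta\in\mathbf Z(\mathcal OC)$, and (4.1) shows that $e_\beta$ commutes with $\Theta$.

The block $\beta$ contains a character of $p'$-degree. Hence every block of $C$ covered by $\beta$ contains such a character $\chi$. On $p$-elements, $\chi$ is congruent to $\chi(1)$ modulo the maximal ideal of $\mathcal O$. Thus $\kappa_h$ acts on $\chi$ by a scalar congruent to $\prod_x|H_h:C_{H_h}(x)|$. This is a unit because $P$ is abelian.

Therefore $e_\beta\kappa_h$ is invertible in $e_\beta\mathbf Z(\mathcal OC)$. The inverse of $\Theta$ on $\operatorname{CF}(\beta)$ sends $f$ to the function $h\mapsto|H:H_h|^{-1}f\bigl(h(e_\beta\kappa_h)^{-1}\bigr)$. ∎

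Put $e'=\sum_{h\in H}e_B(h)h$, and define endomorphisms of $\operatorname{CF}(H)$ by
$$\Delta=\Psi e_B\Phi,\qquad \Delta_0=\Theta e'\Theta,\qquad \Delta_1=\Delta-\Delta_0 .$$

The function $g\mapsto e_B(g)$ is invariant under the maps $g\mapsto\alpha(g)^u$ in $\Gamma_B$. So the scalar by which $e'$ acts on an irreducible character is unchanged by these maps. Central translations also commute with $e'$. Hence $\Delta$ and $\Delta_0$ commute with $\Gamma_B$.

The equality $\beta^G=B$ implies that the modular central character of $\beta$ takes the value $1$ on $e'$. By Lemma 4.3,
$$\Delta_0\text{ commutes with }e_\beta\text{ and is invertible on }\operatorname{CF}(\beta).\tag{4.2}$$

## 5. Chains of walls

Fix $M\ge1$ and consider *sites* $i=0,\dots,3M-1$. If $i\equiv0,2\pmod3$, give site $i$ variables $y_{i,x}$ $(x\in P)$. If $i\equiv1\pmod 3$, give it a single variable $y_i$. Let $K$ be the Gauss completion of the rational function field in all these variables over $\mathbb Q_p(\zeta)$.

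For a parameter $q$ put $z_i=q^iz$. Place a mark at $z_i=y$ for each variable $y$ of site $i$. When $0<|q|<1$, the circles $|z_i|=1$ have increasing radii, and those with $i\equiv 0,2\pmod 3$ are walls. The walls divide the line into closed *regions* of two kinds:

- the *gaps* $\{|z_{3j}|\ge1\ge|z_{3j+2}|\}$, for $0\le j<M$;
- the *$H$-regions* $\{|z_0|\le1\}$, $\{|z_{3M-1}|\ge1\}$, and $\{|z_{3j-1}|\ge1\ge|z_{3j}|\}$ for $0<j<M$.

The gaps are pairwise disjoint, and each wall bounds an $H$-region.

Fix $h\in H$, and let $\mathcal M$ parametrize the pointed $G$-covers with $m_0=h$. It is finite étale over the open subset of the $q$-line where $q\ne0$ and the marks are distinct.

Let $S$ be a connected component of the part of $\mathcal M^{\rm an}$ above $0<|q|<1$. Write $\deg S$ for its degree over this punctured disc, and $Y_s$ for the cover at $s$. We first show that the properties we count are constant on $S$.

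**Proposition 5.1.** *Fix a wall $|z_i|=1$. Either all or none of the covers $Y_s$, for classical $s\in S$, are full on it. In the first case there is a monic $\rho\in O_K[z_i]$ such that the family has an $H$-reduction over $U\times S$, where*
$$U=\{|z_i|=1,\ |\rho(z_i)|=1\}.$$

*Proof.* Write $z$ for $z_i$. The marks are disjoint sections over $O_K[[q]][1/pq]$. The normalization of $O_K[[q]]$ in the pullback of $\mathcal M$ is a finite product of complete normal local domains. As $S$ is connected, it belongs to one factor $(\Lambda,\mathfrak n)$.

Elements of $\Lambda$ are analytic functions on $S$, and those in $\mathfrak n$ have absolute value less than $1$. A nonzero element of $\Lambda$ divides a nonzero element of $O_K[[q]]$. So it cannot vanish at every classical point of $S$.

Let $\rho_0$ be the product of $z$ and the equations of the marks. For a variable $y$ of site $i'$, we write the equation as $z-q^{i-i'}y$ if $i'\le i$, and as $1-q^{i'-i}z/y$ if $i'>i$. Apply Lemma 3.3 to $\mathcal R=\Lambda[z,1/\rho_0]$, $\partial=d/dz$ and the cover $Y/R$. Its hypothesis holds because the relevant primes contain $pq$ and so are extended from $\Lambda$. We obtain a module $V$.

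*Construction of a projector.* The quotient $V/\mathfrak nV$ is finite over $\tilde K[z,1/\tilde\rho_0]$, and $\theta$ acts linearly on it. So $\theta$ satisfies a polynomial $t^a\psi(t)$ over this ring, with $\psi(0)\ne0$.

Choose a monic $\rho\in O_K[z]$ with unit constant term, divisible by $\prod_x(z-y_{i,x})$, such that $\psi(0)$ is invertible in $\tilde K[z,1/(z\tilde\rho)]$. Lift $\psi/\psi(0)$ to a polynomial $\phi(t)$ over $O_K[z,1/(z\rho)]$.

Let $\hat{\mathcal R}$ be the $\mathfrak n$-adic completion of $\Lambda[z,1/(z\rho)]$. The element $\rho_0$ is a unit in it, so we may put $\hat V=V\otimes_{\mathcal R}\hat{\mathcal R}$. The operators
$$(t\phi)(\theta)\qquad\text{and}\qquad\phi(\theta)^2-\phi(\theta)$$
on $\hat V$ are $\Lambda$-linear and nilpotent modulo $\mathfrak n$. Hence they are topologically nilpotent. Since $p\in\mathfrak n$, the sequence $\phi(\theta)^{p^m}$ converges to a projector $\hat\Pi$.

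*Specialization.* For classical $s$, let $A_s$ be the algebra of $Y_s/R$ over the Gauss field of the wall. Specialization $\hat V\to A_s$ is continuous and commutes with $\theta$, and its image spans $A_s$. By Lemma 3.1(1), $t\tilde\phi$ vanishes at every $\omega_\lambda$ of $A_s$. By Lemma 3.1(2), $\hat\Pi$ specializes to the projector $\Pi$ of $A_s$.

The ring $\hat{\mathcal R}$ is the completion of a free $\Lambda$-module, so its specializations are jointly injective. The same then holds for $\hat V[1/pq]$, which is a $\bar G$-Galois algebra over $\hat{\mathcal R}[1/pq]$. Consequently $\hat\Pi$ is linear over that ring, and
$$\hat\Pi=\sum_g a_g\,g\qquad\text{with }a_g\in\hat V[1/pq].$$

The $a_g$ are analytic functions on the cover of $U\times S$. On the fibre at a classical point $s$, the function $a_1$ is the constant $1/|Z_L|$. It takes finitely many values and $S$ is connected, so $|Z_L|$ is independent of $s$. If it equals $|Z|$, the formula of Lemma 3.2 gives the required reduction. ∎

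**Proposition 5.2.** *Suppose the covers in $S$ are full on all walls. If one classical $Y_s$ has an $H$-reduction over a given region, then the whole family has one over that region. In this case the weight of each wall bounding the region is constant on $S$.*

*Proof.* By (F3), the reduction extends to all parameters near $s$. By uniqueness, it agrees there with the idempotent $\varepsilon$ of Proposition 5.1 on each bounding wall.

Let $\ell$ run through the linear forms on the finite locally free algebra of the normalized cover over $\mathbb A^1\times\mathcal M$. For the outermost disc, use the coordinate $1/z$. On a bounding wall, $\ell(\varepsilon)$ has a unique Mittag-Leffler expansion
$$\sum_{m\in\mathbb Z}c_mz_i^m+\sum_{m\ge1}\frac{r_m(z_i)}{\rho(z_i)^m},\qquad\deg r_m<\deg\rho,$$
with coefficients analytic on $S$. These functions extend over the region exactly when all the $r_m$ vanish and:

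- for an annulus, the Laurent series on its two walls agree as series in $z$;
- for a disc, the Laurent series has no polar part at the centre.

These conditions are identities between analytic functions on the connected smooth curve $S$. They hold on a nonempty open set, so they hold everywhere. Thus $\varepsilon$ extends over the family of regions. By the identity theorem, the extension still defines an $H$-reduction $Y'$.

It remains to treat the weight. Local monodromy classes are locally constant in families, so we may assume that $Y'/C$ is étale over the wall. Pass to a finite étale cover of $S$ that trivializes $Y'/C$ along $z_i=1$. By (F4), the pullback of $Y'/C$ under $z_i=\tau^{|H:C|}$ is then trivial in every fibre. By (F3), it is trivial locally on the base.

After a finite extension of $K$, the components of $Y'/C$ and their points above the marks are therefore locally constant. So are the monodromy classes at those points, and hence so is $w$. ∎

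Call $S$ *admissible* if its covers are full on all walls and have $H$-reductions over all $H$-regions, the innermost reduction containing the base point. Call a gap *broken* for such an $S$ if its covers have no $H$-reduction over that gap.

For admissible $S$ and $f\in\operatorname{CF}(H)$, put
$$c_f(S)=\Bigl(\prod_{\text{walls}}w\Bigr)\Bigl(\prod_{j=0}^{M-1}e_B(g_j)\Bigr)f(m_\infty)\in\mathcal O .$$
Here $g_j$ is the local monodromy at the mark of site $3j+1$, and $m_\infty$ is computed in the outermost reduction. By Propositions 5.1 and 5.2, these notions do not depend on the classical point of $S$ used to evaluate them.

**Proposition 5.3.** *For $\epsilon_0,\dots,\epsilon_{M-1}\in\{0,1\}$,*
$$(\Delta_{\epsilon_0}\cdots\Delta_{\epsilon_{M-1}}f)(h)=\sum_S\deg(S)\,c_f(S),$$
*where $S$ runs through the admissible components whose broken gaps are exactly those with $\epsilon_j=1$.*

*Proof.* The right side can be computed on the geometric fibre above any classical $q$. We take $|q|$ small.

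For each site, choose representatives of the finitely many pointed covers of the $z_i$-line that have only the marks of that site. Algebraic Puiseux series converge. So there is $r<1$ such that all these covers are induced from Kummer covers on $0<|z_i|\le r$ and on $1/r\le|z_i|<\infty$. Take $|q|<r^2$ and fix $q^{1/n}$. On each representative choose a Puiseux point at infinity, so that $m_\infty$ becomes an element of $G$.

Consider sequences $(Y_0,\dots,Y_{3M-1})$ of representatives with
$$m_0(Y_0)=h,\qquad m_0(Y_{i+1})=m_\infty(Y_i).$$
Glue $Y_i$ to $Y_{i+1}$ over the annulus $1/r\le|z_i|\le r/|q|$, matching the chosen point of $Y_i$ with the base point of $Y_{i+1}$. By GAGA the result is a pointed algebraic cover with all the marks.

The sequence can be recovered from the glued cover. Its restriction to the first piece determines $Y_0$, since isomorphisms of Kummer covers extend over the Kummer end. The chosen point of $Y_0$ then determines the base point of the next piece, and so on. By (F1), the number of sequences and the number of pointed covers with $m_0=h$ are both $|G|^{\#\text{marks}}$. So gluing is a bijection, for any choice of the points at infinity.

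Fix a set $J$ of gaps. We sum $c_f$ over the admissible covers for which the gaps in $J$ are unbroken. Whenever a reduction is required on the outer side of a site, choose the point at infinity inside that reduction. The reduction continues into the next site exactly when that site has a reduction containing its base point.

The sum therefore factors as a product of operators. The three sites of a gap outside $J$ contribute $\Psi$, $e_B$ and $\Phi$. In a gap in $J$, all three covers are induced from pointed $H$-covers, and they contribute $\Theta$, $e'$ and $\Theta$. We obtain the product with $\Delta_0$ in the positions in $J$ and $\Delta$ in the others. Inclusion–exclusion gives the formula. ∎

## 6. Components of degree prime to $p$

We now examine $S$ as $|q|\to1$.

**Proposition 6.1.** *If $S$ is admissible and $p\nmid\deg S$, then $S$ has fewer than $|Z|^2$ broken gaps.*

*Proof.* **Step 1: a tame boundary point.** Let $E_0$ be the completed residue field of the Gauss point of the $q$-line. For $r$ close to $1$, the part of $S$ above $r<|q|<1$ is a disjoint union of branches. Each branch issues from a point of $\mathcal M^{\rm an}$ above the Gauss point, and the degrees of the branches add up to $\deg S$.

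Choose a branch of degree prime to $p$. Let $s_0\in\overline S$ be its point, with completed residue field $E$. The degree of the branch is the local degree of the associated rank two valuation. It is therefore divisible by the ramification index of $E/E_0$ and by the inseparable degree of $\tilde E/\tilde E_0$. So $E/E_0$ is tame.

Let $F$ be the Gauss completion of $E(z)$, and let $A$ be the algebra of $Y_{s_0}/R$ over $F$.

**Step 2: $A$ is full for $d/dz$.** Let $\xi_s$ be the Gauss point of $|z|=1$ in the fibre at $s$. It depends continuously on $s$.

Take a factor $L$ of $A$, with Galois group $D$. On $L^{Z_L}$, the operator $\theta$ has norm less than $1$ for the norm used in Lemma 3.1. Choose an orthogonal $F$-basis $(v_a)$ of $L^{Z_L}$. Then
$$\theta v_a=\sum_{a'}b_{a'a}v_{a'},\qquad |b_{a'a}|\,\|v_{a'}\|<\|v_a\|.\tag{6.1}$$

By (F3), $L$ spreads to a $D$-cover $Y_L$ near $\xi_{s_0}$. After a small perturbation we may take the $v_a$ to be analytic on $Y_L/Z_L$. Near $\xi_{s_0}$ they remain a basis, and the strict inequalities (6.1) persist with the same numbers $\|v_a\|$.

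So for classical $s\in S$ near $s_0$, the operator $\theta$ is topologically nilpotent on the algebra of $Y_L/Z_L$ at $\xi_s$. The same holds for its $\bar G$-translates. Hence the projector $\Pi$ at $s$ has rank at least $|\bar G|/|Z_L|$. This rank is $|\bar G|/|Z|$, because $Y_s$ is full on the first wall. Thus $|Z_L|=|Z|$, and $Z_L=Q_L^{\,p^{k-1}}$.

**Step 3: a derivation of bounded degree.** Let $x_1,\dots,x_l$ be the $z$-coordinates of all the marks. Then $E_0$ is the Gauss completion of $\mathbb Q_p(\zeta)(q,x_1,\dots,x_l)$. By Step 1, the derivations $\partial_j=\partial/\partial x_j$ are contracting on $E$. Extend them to $F$ by $\partial_jz=0$, and put
$$\delta=z\frac{\partial}{\partial z}+\sum_jx_j\partial_j .$$

If $\lambda$ is nontrivial on $Z_L$, then $\omega_\lambda(z\,\partial/\partial z)\ne0$. So $\omega_\lambda(\delta)$ or some $\omega_\lambda(\partial_j)$ is nonzero. These values depend only on $\lambda|_{Z_L}$, by (3.2) and Step 2.

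Since $\tilde E$ is infinite, we can choose a set $I$ of fewer than $|Z|$ indices, and constants $c,c_j\in O_E$, such that
$$\partial=\prod_{j\in I}(z-x_j)\cdot\Bigl(c\,\delta+\sum_{j\in I}c_j\partial_j\Bigr)$$
satisfies $\omega_\lambda(\partial)\neq0$ for every such $\lambda$. From now on we use this $\partial$. It defines the same groups $Z_L$ and the same projector $\Pi$.

We have $\delta(z-x_j)=z-x_j$. It follows that $\partial$ preserves $O_E[z]$, its height one prime above $p$, and the ideals $(z)$ and $(z-x_j)$ for **all** $j$. So Lemma 3.3 applies. By Cayley–Hamilton, there is a monic polynomial $\phi_0$ over $O_E[z]$ with $\phi_0(\theta)V\subset pV$. By Lemma 3.1(1), every $\omega_\lambda$ is integral over $\tilde E[z]$.

The same argument applies to $z^{-|I|}\partial$ on $O_E[z^{-1}]$. It shows that $z^{-|I|}\omega_\lambda$ is integral over $\tilde E[z^{-1}]$.

Write $\mathsf F(t)=t\,\mathsf F_1(t)$. Then $\mathsf F_1\in\tilde E[z][t]$. Its constant term is, up to sign, the product of the $|Z|-1$ nonzero values of $\omega_\lambda$. So $\mathsf F_1(0)$ is a nonzero polynomial in $z$ of degree at most
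$$|I|\,(|Z|-1)<|Z|^2 .$$

**Step 4: extending the reduction.** Let $\rho\in O_E[z]$ be a monic polynomial whose reduction is a scalar multiple of $\mathsf F_1(0)$. Lift $\mathsf F_1/\mathsf F_1(0)$ to a polynomial $\phi$ over $O_E[z,1/\rho]$.

Let $\mathcal B$ be the algebra of the normalization of $Y_{s_0}/R$ over the affinoid
$$U_0=\{|z|\le1,\ |\rho(z)|\ge1\}.$$
It is closed in $A$. By Lemma 3.3 it is stable under $\theta$, and hence under $\phi(\theta)$. By Lemma 3.1(2) it is stable under $\Pi$.

The coefficients $a_g$ of $\Pi$ therefore lie in the total ring of fractions of $\mathcal B$. So does the idempotent $\varepsilon$ of Lemma 3.2. As $\mathcal B$ is normal, $\varepsilon\in\mathcal B$. Thus $Y_{s_0}$ has an $H$-reduction over $U_0$.

Perturb the coefficients of $\rho$ so that they are analytic near $s_0$, keeping $\rho$ monic and $U_0$ unchanged. By (F3) and compactness, there is $r>1$ such that, for every $s$ near $s_0$, the cover $Y_s$ has an $H$-reduction over
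$$\{|z|\le r,\ |\rho_s(z)|\ge1/r\}.$$

Choose a classical $s\in S$ so close to $s_0$ that all gaps lie in $1\le|z|\le r$. A point with $|\rho_s|<1/r$ lies in an open disc $|z-a|<1$ about a root $a$ of $\rho_s$. If $|a|<1$, this disc meets no gap. Otherwise it lies in the circle $|z|=|a|$ and meets at most one gap. Hence at most $\deg\rho<|Z|^2$ gaps are broken. ∎

### Proof of Proposition 2.1

By Propositions 5.3 and 6.1, every word in $\Delta_0,\Delta_1$ containing at least $|Z|^2$ letters $\Delta_1$ is zero modulo $p$ on $\operatorname{CF}(H)$.

Let $\mathcal A\subset\operatorname{End}_{\mathcal O\Gamma_B}(\operatorname{CF}(H))$ be the $\mathcal O$-algebra generated by $\Delta_0$ and $\Delta_1$. The two-sided ideal $\mathcal I$ generated by $\Delta_1$ is topologically nilpotent, so it lies in the Jacobson radical of $\mathcal A$.

The residue field of $\mathcal O$ is finite, so the limits
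$$\eta=\lim_m\Delta^{m!},\qquad \eta_0=\lim_m\Delta_0^{m!}$$
exist. They are the Fitting projectors onto the parts where $\Delta$ and $\Delta_0$ are invertible. They are congruent modulo $\mathcal I$, and hence conjugate by the unit $\eta\eta_0+(1-\eta)(1-\eta_0)$. Their images are therefore isomorphic $\mathcal O\Gamma_B$-modules.

By (4.2), $\operatorname{CF}(\beta)$ is a direct summand of $\operatorname{im}\eta_0$. The map $\Delta=\Psi e_B\Phi$ is invertible on $\operatorname{im}\eta$ and factors equivariantly through $\operatorname{CF}(B)$. So $\operatorname{im}\eta$ is isomorphic to a direct summand of $\operatorname{CF}(B)$. ∎

## 7. Proofs of the main results

We use two published theorems.

- **Kessar–Malle [KM].** Every irreducible character in a block with abelian defect groups has height zero.
- **Cabanes–Späth [CS].** For every finite group, $|\operatorname{Irr}_{p'}(G)|=|\operatorname{Irr}_{p'}(N_G(P))|$.

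### Proof of Theorem B

We first show, by induction on $|P:O_p(G)|$, that $\operatorname{CF}(b)$ is isomorphic to a direct summand of $\operatorname{CF}(B)$. If $P$ is normal there is nothing to prove. Otherwise $N_H(P)=N$ and $O_p(H)>O_p(G)$, and $\Gamma_B$ restricts into the corresponding group for $(H,\beta)$. The claim follows from the induction hypothesis for $H$ and Proposition 2.1.

In particular, $|\operatorname{Irr}(b)|\le|\operatorname{Irr}(B)|$ for every block $B$ with defect group $P$. By [KM], the union of the sets $\operatorname{Irr}(B)$ is $\operatorname{Irr}_{p'}(G)$, and the union of the sets $\operatorname{Irr}(b)$ is $\operatorname{Irr}_{p'}(N)$. By [CS], all the inequalities are equalities. So the summand is the whole module. ∎

### A standard observation

**(∗)** *Let $Q\le P$ and $C_G(Q)\le X\le N_G(Q)$. Every block of $X$ inducing $B$ has defect group $P$. Brauer correspondence matches these blocks with the blocks of $X\cap N$ inducing $b$.*

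Indeed, a defect group $D$ of such a block contains $Q$, so $C_G(D)\le X$. A root of the block then gives a self-centralizing $B$-subpair $(D,e)$. Hence $D$ contains its centralizer in some defect group of $B$ [AB]. That defect group is abelian, so $D$ is a Sylow subgroup. The second assertion follows from the first main theorem and transitivity of block induction.

### Proof of Theorem A

If $(\alpha,\sigma)$ does not fix $B$, then it does not fix $b$, and all the counts are zero. So assume that it fixes $B$, and write $\sigma(\zeta)=\zeta^u$.

(1) For $\gamma(g)=c\,\alpha(g)^u$ we have
$$\chi\circ\gamma=\nu_\chi(c)\cdot(\sigma\circ\chi\circ\alpha),$$
where $\nu_\chi$ is the character of $\mathbf Z(G)$ below $\chi$. The trace of $\gamma$ on $\operatorname{CF}(B)$ is therefore the sum of $\nu_\chi(c)$ over the characters $\chi\in\operatorname{Irr}(B)$ fixed by $(\alpha,\sigma)$. The same holds for $b$. Theorem B and linear independence of the characters of $\mathbf Z(G)$ give (1).

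Taking $\alpha=1$ gives the Alperin–McKay–Navarro equality for $B$, since all heights are zero. Summing over $B$ gives the McKay–Navarro equality.

(2) We use induction on $|G|$. The action on Brauer characters depends only on $u$ modulo $n_{p'}$, so we may assume $u\equiv1\pmod{n_p}$. Let $l$ and $l'$ be the numbers of fixed points in $\operatorname{IBr}(B)$ and $\operatorname{IBr}(b)$.

By Brauer's second main theorem, $\operatorname{CF}(B)[1/p]$ is the direct sum of its subspaces supported on the $p$-sections. The subspace for a $p$-element $x$ is identified with the span of the Brauer characters of $C_G(x)$ in blocks inducing $B$. The same description holds for $b$. Since $P$ is abelian, the sections in both groups are indexed by the $N$-classes in $P$.

Only classes fixed by $\alpha$ contribute to the trace of $g\mapsto\alpha(g)^u$. For such a class, compose $\alpha$ with conjugation by an element of $N$ so that it fixes a representative $x$.

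- If $x\notin\mathbf Z(G)$, the contributions for $B$ and $b$ agree, by (∗) and induction applied to $C_G(x)$.
- If $x\in\mathbf Z(G)$, the contributions are $l$ and $l'$.

The total traces agree by Theorem B. Hence
$$\bigl|\{x\in P\cap\mathbf Z(G):\alpha(x)=x\}\bigr|\cdot(l-l')=0,$$
and so $l=l'$. ∎

### Proof of Corollary C

(1) For abelian defect groups, the classes of $B$-weights are naturally identified with $\operatorname{IBr}(b)$. The group $\mathcal H_B$ acts on Brauer characters through a cyclic quotient. A finite set with an action of a cyclic group is determined by its permutation character. So Theorem A(2) gives the bijection.

(2) By (∗) and [KM], only the defect $d$ with $p^d=|P|$ occurs. Consider the pairs $(\mathbb D,e)$, where $e$ is a block of $G_{\mathbb D}$ inducing $B$. Every $G$-orbit of such pairs has a member whose chain lies in $P$. By Sylow's theorem in $G_{\mathbb D}$, two such members are $G$-conjugate only if they are $N$-conjugate.

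By (∗), Brauer correspondence matches these $N$-orbits equivariantly with the $N$-orbits of the analogous pairs $(\mathbb D,e_0)$ for $b$. Theorem A, applied to $G_{\mathbb D}$, shows that the stabilizer of $(\mathbb D,e)$ has the same permutation character on $\operatorname{Irr}(e)$ and on $\operatorname{Irr}(e_0)$. Hence $\mathcal C^d(B)_\pm/G$ has the same permutation character as the corresponding set for $N$ and $b$, formed with chains starting at $O_p(G)$.

In $N$, adjoining or deleting $P$ as the last term preserves the stabilizer of a chain and reverses its parity. This operation is defined because $P\ne O_p(G)$, and it is equivariant. The two permutation characters are therefore equal. ∎
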